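# Special $L$-values and Selmer groups of definite unitary groups of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an imaginary quadratic field, $p>n+2$ a prime split in $E$, $\pi$ an automorphic representation of trivial weight and level prime to $p$ of a definite unitary group in $n$ variables, and $\chi$ a Hecke character of infinity type $(k,0)$ with $k>n$. Using Eisenstein congruences on $\mathrm U(n+1,1)$, we prove that the $p$-part of the critical standard $L$-value of $\pi$ twisted by $\chi^{-1}$, divided by its CM period, divides the order of the associated Selmer group, under certain local and residual conditions. The rank is arbitrary and $\pi$ need not be ordinary. The required non-vanishing modulo $p$ of Klingen Eisenstein series is obtained by iterating Ribet's method along products of theta series.

## 1. Introduction

Let $p$ be a prime which splits as $\mathfrak p\bar{\mathfrak p}$ in an imaginary quadratic field $E$. We prove the lower bound for Selmer groups predicted by the Bloch–Kato Tamagawa Number Conjecture [BK] for standard $L$-values of definite unitary groups of any rank, with no loss of a power of $p$. The main tool is a new way of showing that Klingen Eisenstein series do not vanish modulo $p$.

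The statement needs some notation. Let $V$ be a positive definite Hermitian space over $E$ of dimension $n\ge2$, and $H=\mathrm U(V)$. Let $S\not\ni p$ be a finite set of primes containing $2$ and the primes ramified in $E$. Fix a lattice in $V$ which is self-dual outside $S$, with stabilizer $U^S\subset H(\mathbb A_f^S)$. Let $\pi$ be an automorphic representation of $H$ with $\pi_\infty$ trivial and $\pi^{U^S}\neq0$. Its Galois representation $r_\pi$ has Hodge–Tate weights $0,\dots,n-1$, and we put $\rho_\pi=r_\pi(-1)$.

Let $\chi$ be a Hecke character of $E$, unramified outside $S$, of *weight* $k$, meaning that $\chi_\infty(z)=z^{-k}$. Its Hodge–Tate weights are $k$ at $\mathfrak p$ and $0$ at $\bar{\mathfrak p}$. Write $\chi|_{\mathbb A^\times}=\chi^+|\cdot|^{-k}$, with $\chi^+$ of finite order. Let $\Omega$ be the period of a Néron differential on an elliptic curve with complex multiplication by $\mathcal O_E$. We set
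$$L^{\rm alg}_S(\pi,\chi)=\prod_{i=0}^{n-1}\Gamma(k-i)(2\pi\sqrt{-1})^{i}\cdot\frac{L^S(0,r_\pi\otimes\chi^{-1})}{\Omega^{nk}},$$
$$\mathrm{Sel}_S(\pi,\chi)=\ker\Big(H^1(\Gamma_{E,S\cup\{p\}},\rho_\pi^\vee\otimes\chi\otimes\mathbb Q_p/\mathbb Z_p)\to H^1(D_{\mathfrak p},\rho_\pi^\vee\otimes\chi\otimes\mathbb Q_p/\mathbb Z_p)\Big).$$
We write $\operatorname{len}\mathrm{Sel}_S(\pi,\chi)\in[0,\infty]$ for the valuation of the Fitting ideal of the Pontryagin dual. The main result, proved in Section 6.4, is the following.

**Theorem.** *Let $p>n+2$ and $k\ge n+1$. Assume:*

- *(IRR) $\bar\rho_\pi$ is absolutely irreducible;*
- *(PS) for each $v\in S$ not split in $E$, the group $H(\mathbb Q_v)$ is quasi-split and $\pi_v$ is a full principal series;*
- *(DIST) $\bar\chi|_{D_{\mathfrak p}}$ is not a constituent of $\bar\rho_\pi|_{D_{\mathfrak p}}$, and the reduction of $\chi^+(p)^n$ is not $1$.*

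*Then*
$$\operatorname{ord}_pL^{\rm alg}_S(\pi,\chi)\ \le\ \operatorname{len}\mathrm{Sel}_S(\pi,\chi).$$

**Remark.**

1. Nothing is assumed at the split primes of $S$, and no auxiliary $L$-value or Fourier coefficient is assumed to be a unit.
2. For $n=2g+1$, the theorem applies by base change and descent to standard $L$-functions of Siegel cusp forms of genus $g$ and weight $g+1$, and to $\mathrm{Sym}^{2g}$ of elliptic curves, whenever the hypotheses hold. Supersingular $p$ is allowed.
3. We prove one inequality, and only in trivial weight. Hypothesis (DIST) excludes conjugate self-dual twists. The twist by a finite order character studied in [Zh] lies outside our range.

When the Euler factor at $\bar{\mathfrak p}$ is a unit, the expected statement is the following.

**Conjecture** (Bloch–Kato). *The inequality in the theorem is an equality.*

Lower bounds of this kind come from Ribet's strategy [Ri]: one lifts $\pi$ to a larger group and finds congruences with forms that are not lifts. The obstacle is that the lift may vanish modulo $p$. In Zhang's work [Zh] on theta lifts of Siegel modular forms of genus $2$, the unknown power of $p$ dividing the lift is placed in a modified archimedean factor.

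For Klingen Eisenstein series the obstacle was overcome by Skinner–Urban [SU] on $\mathrm U(2,2)$, by Hsieh [Hs] on $\mathrm U(2,1)$, and by Wan [W1] and Castella–Liu–Wan [CLW] on $\mathrm U(3,1)$. The last three works concern our $L$-values for $n\le2$, in $p$-adic families. They express a Fourier–Jacobi coefficient through $L$-values whose non-vanishing modulo $p$ is known, which is special to low rank. In general rank, Eischen–Wan [EW] constructed the Eisenstein families, and Wan [W2] showed for ordinary $\pi$ that a vanishing $L$-value forces an infinite Selmer group. We know of no earlier integral bound in arbitrary rank.

Our argument runs as follows. The Fourier–Jacobi coefficients of the Eisenstein series of a form $f$ are given by the $L$-values, in weight $k-1$, of the products $\theta f$ with $\theta$ a theta series. We use Ribet's argument in contrapositive form: if the $L$-value of $f$ is divisible by $p$ and its Selmer group is small, then the $L$-values of all the $\theta f$ are nearly as divisible. A tame anticyclotomic twist makes the Selmer groups of all forms of a given level small at once, so this step can be repeated. Theta series separate points modulo $p$, so after finitely many steps a Siegel Eisenstein series must vanish modulo $p$ at too many CM points. This contradicts its $q$-expansion.

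The iteration appears to be new. We borrow the matrix algebras of Bellaïche–Chenevier [BC1], Ikeda's description of Fourier–Jacobi coefficients [I1], Hida's use of the density of CM points [Hi], and the use of auxiliary primes to shrink Selmer groups as in [MR]. Lemma 4.6 is a tame norm relation of the kind found in [LS], proved with the Brauer homomorphism of Treumann–Venkatesh [TV].

Section 2 recalls the facts on modular forms that we use. Section 3 studies Eisenstein series and theta series. In Section 4 we choose the local data, and in Section 5 we construct the twists. Section 6 contains the congruence argument and the proof of the theorem.

**Notations.**

1. We fix $\mathbb C\simeq\overline{\mathbb Q}_p$ inducing $\mathfrak p$. We put $\mathcal O=\overline{\mathbb Z}_p$, with maximal ideal $\mathfrak m$ and valuation $\operatorname{ord}$. An element of an $\mathcal O$-lattice is *primitive* if it is non-zero modulo $\mathfrak m$. The valuation of a function is the least valuation of its values. We write $\mathcal O_0$ for the integers of a sufficiently large finite extension of $\mathbb Q_p$.
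2. $\Gamma_{E,\Sigma}$ is the Galois group with ramification restricted to $\Sigma$, $D_w$ is a decomposition group, and $c$ is complex conjugation. Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$.
3. $\xi$ is the quadratic character of $E$. We fix a Hecke character $\mu$ of weight $1$ with $\mu^+=\xi$, unramified at $p$ and at the inert primes.
4. For $\chi$ of weight $k$ we put $\chi'=(\chi^c)^{-1}\epsilon^{-n-1}$ and $\eta_\chi=\chi^+\xi^n\epsilon^{n+1-k}$. Thus $\eta_\chi$ is the odd extension of $\chi/\chi'$ to $\Gamma_{\mathbb Q}$, and $\eta_{\chi\mu^{-1}}=\eta_\chi\xi\epsilon$.
5. For a Dirichlet character $\tau$ we put $\lambda(j,\tau)=\Gamma(j)(2\pi\sqrt{-1})^{-j}L^S(j,\tau)$. We put $\lambda_\chi=\lambda(k-n,(\chi^+)^{-1}\xi^n)$.
6. $U^S$ has volume $1$. For $v\in S$, open pro-$v$ subgroups have volume a power of $v$. Right translation and right convolution are denoted by $R$.

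## 2. Modular forms on unitary groups

### 2.1. The definite group

Let $\mathcal A_S$ be the module of locally constant functions $H(\mathbb Q)\backslash H(\mathbb A_f)/U^S\to\mathcal O$. Its Hecke algebra is generated by the spherical operators at split primes outside $S\cup\{p\}$.

Each automorphic representation $\sigma$ occurring in $\mathcal A_S$ has a Galois representation $\rho_\sigma=r_\sigma(-1)$ with $\rho_\sigma^c\simeq\rho_\sigma^\vee\epsilon^{-n-1}$. It is unramified outside $S\cup\{p\}$, crystalline at $p$, and compatible with the local Langlands correspondence at split primes ([Sn], [CH]). In Lemma 4.1 only, we also use compatibility with local base change at non-split primes, for $\sigma$ with cuspidal base change. This is part of the endoscopic classification [Mo], [KMSW], whose remaining inputs are supplied by [AG+] and [HD].

Let $S'\supset S$ be obtained by adding split primes other than $p$, and let $P$ be the product of the Euler factors removed. It is non-zero for $k>n$, by the Jacquet–Shalika bound. Restricting to inertia at the new primes gives
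$$\operatorname{ord}L^{\rm alg}_{S'}=\operatorname{ord}L^{\rm alg}_S+\operatorname{ord}P,\qquad \operatorname{len}\mathrm{Sel}_{S'}\le\operatorname{len}\mathrm{Sel}_S+\operatorname{ord}P.\tag{2.1}$$
So we may enlarge $S$ by split primes. We assume from now on that $\mu$ is unramified outside $S$, that $\mathcal O_E[1/S]$ is principal, and that $H(\mathbb A_f)=H(\mathbb Q)H(\mathbb Q_S)U^S$.

### 2.2. Holomorphic forms

Multiply the form on $V$ by a square root of the discriminant of $E$ to make it skew-Hermitian. Let $V^-$ be $V$ with the opposite form, and let $Ee\oplus Ee'$ be a hyperbolic plane. Put
$$V_n=V\oplus V^-,\qquad W=V^-\oplus Ee\oplus Ee',\qquad V_{n+1}=V\oplus W,$$
$$G_N=\mathrm U(V_N)\simeq\mathrm U(N,N),\qquad G=\mathrm U(W).$$
Let $z_0$ be the CM point for $G_n$ fixed by $(H\times H)(\mathbb R)$.

We consider forms of scalar weight $k$ and neat level prime to $p$, with the integral structure given by the PEL moduli spaces. When we evaluate at $z_0$, or restrict from $G_{n+1}$ to $H\times G$, we always include the factor $(2\pi\sqrt{-1}/\Omega)^{nk}$ comparing the complex and integral frames. The *$q$-expansions* of a form on $G$ are those of the restrictions of its $G(\mathbb A_f^p)$-translates to $\mathrm{SU}(Ee\oplus Ee')=\mathrm{SL}_2$. We use the following known facts.

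**(M1)** The $q$-expansion principle holds on $G_N$, both for classical forms and on the ordinary locus. Prime-to-$p$ translation, the restrictions above and evaluation at $z_0$ preserve integrality ([La], [Hs], [EHLS]).

**(M2)** Fix a level for $G$. For large $k$, an integral form whose constant terms are all divisible by $x\in\mathcal O$ is congruent modulo $x$ to an integral cusp form. Indeed, the minimal compactification adds finitely many disjoint sections and the Hodge bundle is ample on it [La], so Serre vanishing applies.

**(M3)** Let $\phi$ be the Satake parameter of $G$ at $\mathfrak p$, normalized as crystalline Frobenius. For $k>n+1$, the coefficients of $\det(X-p^k\phi^{-1})$ are Hecke operators preserving integral forms of weight $k$. They are integral multiples of the normalized operators of Fakhruddin–Pilloni [FP]. We include them in the Hecke algebra of $G$.

**(M4)** A cuspidal eigenform on $G$ of weight $k>n+2$, unramified outside $S$, has a semisimple representation $r$ of $\Gamma_{E,S\cup\{p\}}$ of dimension $n+2$ with $r^c\simeq r^\vee\epsilon^{-n-1}$ ([Sn], [CH]). It has these properties.

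- It is crystalline at $\mathfrak p$ with Frobenius $\phi$. Its weights are $\{1,\dots,n+1,k\}$ at $\mathfrak p$ and $\{0,\dots,n,n+1-k\}$ at $\bar{\mathfrak p}$.
- Its Frobenius eigenvalues at unramified split primes of norm $q$ have absolute value at most $q^{n+2}$.
- It is a sum of representations $r'\otimes(1\oplus\epsilon\oplus\dots\oplus\epsilon^a)$, with $r'$ attached to a twist of a regular algebraic conjugate self-dual cuspidal representation.
- If $r_0$ is an irreducible constituent of such an $r'$ and $r_0^c\simeq r_0^\vee\epsilon^{-n-1}$, the pairing on $r_0$ is symmetric [BC2].

## 3. Siegel Eisenstein series and theta series

### 3.1. Siegel Eisenstein series

Let $\Delta_n\subset V_n$ be the diagonal and $\Delta_n^-$ the antidiagonal. Put $\Delta_{n+1}=\Delta_n\oplus Ee$ and $\Delta_{n+1}^-=\Delta_n^-\oplus Ee'$. Let $P_N$ be the stabilizer of $\Delta_N$, and let $I_N(\chi)$ be the module of smooth functions $s:G_N(\mathbb Q_S)\to\mathcal O$ with
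$$s(bg)=\chi^{-1}(\det b|_{\Delta_N})\,s(g)\qquad(b\in P_N).$$
We view supports as sets of Lagrangians $g^{-1}\Delta_N$. The *big cell* consists of those transversal to $\Delta_N^-$; it is identified with the Hermitian matrices.

Extend $s$ by the spherical vector outside $S$, and by $\det(g)^kj(g)^{-k}$ at infinity, where $j$ is the usual automorphy factor. We choose the square root in Section 2.2 so that $H(\mathbb R)$ fixes this vector. For $k>2N$ put
$$\mathcal E_N(s)(g)=\prod_{i=0}^{N-1}\lambda\big(k-i,(\chi^+)^{-1}\xi^i\big)\sum_{\gamma\in P_N(\mathbb Q)\backslash G_N(\mathbb Q)}s(\gamma g).$$
After multiplication by $\chi\circ\det$, which is a unit on $G_N(\mathbb A_f^p)$, this is a holomorphic form of weight $k$.

Suppose $s$ is supported in the big cell, with Fourier transform $\hat s$. By [Sh, §§18–19], the Fourier expansion is supported on the $\beta>0$ that are integral outside $S$, with coefficients
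$$u_1u_2^k\,\hat s(\beta)\,(\det\beta)^{k-N}\prod_{v\notin S}F_v\big(\beta,\chi^+(v)^{-1}v^{-k}\big).\tag{3.1}$$
Here $u_1,u_2$ are fixed units. The Siegel series $F_v(\beta,X)=\sum a_iX^i\in\mathbb Z[X]$ has degree $d=\mathrm{val}_v\det\beta$, with $a_0=1$ and $a_{d-i}=\pm v^{N(d-2i)}a_i$ ([I2, §2]).

The $i$-th term of $p^{d(k-N)}F_p$ is therefore divisible by $p^{(d-i)(k-2N)}$, so (3.1) is integral. Every element of $I_N(\chi)$ is a sum of translates of sections supported in the big cell. By (M1), *$\mathcal E_N(s)$ is integral for every $s\in I_N(\chi)$.*

### 3.2. Doubling method

The Lagrangians $L\subset V_n$ with $L\cap V=0$ form the open orbit of $H\times H$. For $b\in C_c^\infty(H(\mathbb Q_S),\mathcal O)$, let $s_b$ be the section supported there with $s_b(x,1)=b(x)$. The doubling method ([GPR], [Sh]) gives
$$\chi(\det y)\int_{[H]}f(x)\,\mathcal E_n(s_b)(x,y)\,dx=\big(\mathcal L_\chi R(b)f\big)(y),\tag{3.2}$$
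where $\mathcal L_\chi$ is the operator acting on each $\sigma$ by $L^{\rm alg}_S(\sigma,\chi)$.

**Lemma 3.1.**

1. *For $k>2n$, the operator $\mathcal L_\chi$ preserves $\mathcal A_S$.*
2. *For $\chi$ of any weight, the limit $\mathbf L_\chi=\lim_j\mathcal L_{\chi\mu^{j!}}$ exists. Modulo any power of $p$, the operator $\mathbf L_{\chi\mu^i}$ is periodic in $i$.*
3. *For $k>n$, the operator $\mathbf L_\chi$ acts on $\pi$ by a unit multiple of $L^{\rm alg}_S(\pi,\chi)$.*

*Proof.* Take for $b$ the characteristic function of a small subgroup, so that $s_b$ is supported in the big cell. The integral in (3.2) is a finite sum with unit weights, which gives (1).

Modulo $p^a$, the expansion (3.1) for $\chi\mu^i$ is periodic in large $i$. By (M1), the corresponding forms agree modulo $p^a$ up to a power of the Hasse invariant, which is a unit at $z_0$. This gives (2).

For (3) we follow [Ka] and [EHLS, §4.3]. Replace the spherical section at $p$ by the big cell section with $\hat s_p=1_{\mathrm{GL}_n(\mathbb Z_p)}$. The singular Fourier coefficients now vanish identically. So analytic continuation gives a holomorphic form for every $k>n$, with expansion (3.1) restricted to $p\nmid\det\beta$. As forms on the ordinary locus, these vary continuously with $\chi\mu^i$.

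Evaluate them at the CM points with their canonical subgroups. The section at $p$ then becomes $x\mapsto\chi_{\mathfrak p}^{-1}(\det x)\widehat{1_{\mathrm{GL}_n(\mathbb Z_p)}}(x)$ on $\mathrm{GL}(V_{\mathfrak p})$. The Godement–Jacquet functional equation computes its zeta integral, and shows that
$$L^{\rm alg}_S(\pi,\chi)\cdot L_{\bar{\mathfrak p}}(0,r_\pi\chi^{-1})^{-1}\cdot L_{\mathfrak p}(1,r_\pi^\vee\chi)^{-1}$$
is the limit of the same expression for $\chi\mu^{j!}$. The second factor is continuous and non-zero. The third is $1$ modulo $p^{k-n}$. This gives (3). ∎

### 3.3. Theta series

Let $\omega$ be the Weil representation of $G_n$ for the dual pair $(G_n,\mathrm U(1))$ and the character $\mu^{-1}|\cdot|^{-1/2}$. Let $\mathcal S_S$ be the module of $\mathcal O$-valued Schwartz functions on $\Delta_n(\mathbb Q_S)$. For $\varphi\in\mathcal S_S$ we have an integral form $\theta(\varphi)=\sum_y\varphi(y)q^{yy^*}$ of weight $1$, where $y$ is integral outside $S$. Put $\theta_\varphi(x)=\theta(\varphi)(x,1)$. This lies in $\mathcal A_S$.

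Fix an $\mathcal O_E$-lattice $\Lambda\oplus\Lambda^-\subset\Delta_n\oplus\Delta_n^-$ which is self-dual for the trace form and equals the given lattice outside $S$. Let $m$ be a multiple of $4$ whose prime divisors are the elements of $S$. Let $U(m)\subset H(\mathbb A_f)$ be the intersection with Igusa's group $\Gamma(m^2,2m^2)$. Let $\mathcal S(m)\subset\mathcal S_S$ be the functions on $m^{-1}\Lambda/m\Lambda$.

If $m$ is divisible by a suitable $m_0$, then $U(m)$ fixes $\mathcal S(m)$ pointwise. The same $m_0$ works when $S$ is enlarged. We always assume $m_0\mid m$.

**Lemma 3.2.** *For all large $J$, the products of $J$ functions $\theta_\varphi$ with $\varphi\in\mathcal S(m)$ span $\mathcal A_S^{U(m)}$ over $\mathcal O$.*

*Proof.* Let $\mathcal M$ be the Siegel moduli space of level $\Gamma(m^2,2m^2)$. We first show that $x\mapsto(z_0,(x,1))$ embeds $H(\mathbb Q)\backslash H(\mathbb A_f)/U(m)$ in $\mathcal M(\overline{\mathbb F}_p)$.

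These abelian varieties are canonical lifts, so an isomorphism between two reductions lifts to characteristic $0$. It is $\mathcal O_E$-linear: the two actions of a generator of $\mathcal O_E$ of least norm agree modulo $m^2$ and have Rosati norm less than $m^2/2$. So it comes from a pair $(\gamma_1,\gamma_2)\in H(\mathbb Q)^2$. Neatness of the level gives $\gamma_2=1$, so the two classes coincide.

By Mumford's theorem ([Mu1, §6], [Mu2, §10], and [FC, I.5] for the comparison with the Hodge bundle), the theta constants $\theta(\varphi)$, $\varphi\in\mathcal S(m)$, have no common zero on $\mathcal M_{\overline{\mathbb F}_p}$ and embed it in projective space. Distinct points impose independent conditions on forms of large degree. Nakayama's lemma finishes the proof. ∎

### 3.4. Klingen Eisenstein series

Let $I^\circ_{n+1}(\chi)\subset I_{n+1}(\chi)$ consist of the sections supported where $L\cap V=0$. It is stable under $(H\times G)(\mathbb Q_S)$. For $s$ in it and $f\in\mathcal A_S$, put
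$$\mathcal K(f,s)(g)=\chi(\det g)\int_{[H]}f(x)\,\mathcal E_{n+1}(s)(x,g)\,dx.$$

**Proposition 3.3.** *Let $k>2n+2$.*

1. *$\mathcal K(f,s)$ is an integral form of weight $k$ on $G$. If $f\in\sigma$, it has the Hecke eigenvalues of $\rho_\sigma\oplus\chi\oplus\chi'$.*
2. *Its constant terms are $\lambda_\chi$ times $\mathcal O$-linear combinations of values of $\mathcal L_\chi f$.*
3. *Given $\varphi\in\mathcal S_S$ and $b$, there is $s\in I^\circ_{n+1}(\chi)$ such that, for all $f$, the coefficient of $q$ in $\mathcal K(f,s)$ is a unit times $\big(\mathcal L_{\chi\mu^{-1}}R(b)(\theta_\varphi f)\big)(1)$. The level of $s$ depends only on $\varphi$, $b$ and the conductor of $\chi$.*

*Proof.* (1) Integrality follows from (M1). By the pullback formula [Sh], $\mathcal K(f,s)$ is an Eisenstein series induced from $\sigma$ and the character $(\chi^c)^{-1}|\cdot|^{-(n+1)/2}$ of $\mathrm{GL}(Ee)$. This gives the eigenvalues.

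(2) By the Iwasawa decomposition, it suffices to treat translates by $G(\mathbb Q_S)$, and these only change $s$. In the limit $q\to0$, only the Lagrangians containing $e$ contribute. So $\mathcal E_{n+1}(s)$ tends to a unit times $\lambda_\chi\mathcal E_n(s|_{G_n})$. The section $s|_{G_n}$ is supported in the open orbit, so it equals $s_b$ for some $b$. Now apply (3.2).

(3) The Jacobi group $G_n\ltimes\mathrm{Heis}(V_n)$ acts transitively on the open set of Lagrangians not containing $e$. The stabilizer of $\Delta_n\oplus Ee'$ is $P_n\ltimes\Delta_n$. So the sections supported in this set form the compact induction of a unit-valued character of $P_n\ltimes\Delta_n$.

Integrate over the centre of the Heisenberg group against the standard additive character. By induction in stages, this maps those sections onto $I_n(\chi\mu^{-1})\otimes\mathcal S_S$. The map is onto over $\mathcal O$ because all groups involved have open subgroups of pro-order prime to $p$.

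Lift $s_b\otimes\varphi$ to a section $s$, using a cut-off function along the centre which is independent of $\chi$. Then $s$ has the stated level. For $L$ in its support, the image of $L\cap e^\perp$ in $V_n$ lies in the support of $s_b$. Hence $L\cap V=0$.

By unfolding [I1], the first Fourier–Jacobi coefficient of the Eisenstein series is given by these local maps. At $v\notin S$ the image is the product of the spherical vectors times $L_v(k,(\chi^+)^{-1})^{-1}$. At infinity it is the product of the holomorphic vectors times a unit multiple of $(2\pi\sqrt{-1})^k/\Gamma(k)$. These constants cancel the factor $i=0$ in the normalization of $\mathcal E_{n+1}$, and the remaining factors normalize $\mathcal E_n$ for $\chi\mu^{-1}$. The coefficient is thus a unit times $\theta(\varphi)\mathcal E_n(s_b)$, and (3.2) concludes. ∎

## 4. Choice of local sections

Choose distinct split primes $\ell,\ell'\notin S\cup\{p\}$ and add them to $S$. Let $S^{\rm t}$ consist of $\ell$ and the non-split primes of $S$. We take $m=m_0\ell m'$ with $m'$ prime to $S^{\rm t}$, so the groups $U_v=U(m)_v$ for $v\in S^{\rm t}$ are fixed. We shall define a character $\vartheta=\prod_{v\in S^{\rm t}}\vartheta_v$ of $U(m)$, and put
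$$\mathcal A(m)=\{f\in\mathcal A_S: R(u)f=\vartheta(u)f\text{ for all }u\in U(m)\}.$$
This module is stable under multiplication by $\theta_\varphi$ for $\varphi\in\mathcal S(m)$. The restriction of $\omega$ to $H$ is a multiple of the Weil representation $\omega_H$ of $H$.

### 4.1. Non-split places

**Lemma 4.1.** *For non-split $v\in S$, there is a character $\vartheta_v$ of $U_v$ occurring in $\pi_v\otimes\omega_{H,v}$ with the following property. If $\sigma$ has cuspidal base change and contains $\vartheta_v$, then $H^*(D_v,\bar\rho_\sigma^\vee\bar\chi\bar\mu^i)=0$ for all $i$.*

*Proof.* We first show that $\nu\circ\det$ occurs, for characters $\nu$ of $E_v^1$ of arbitrarily large conductor. Write $V_v=Y\oplus V_0\oplus Y^*$ with $Y$ maximal isotropic, and let $B$ be the Borel subgroup. By (PS), $\pi_v\otimes\omega_{H,v}$ is induced from $\tau\otimes\omega_{H,v}|_B$ for a character $\tau$. It suffices to find $\varphi\ne0$ on which $B\cap U_v$ acts by $\tau^{-1}\cdot\nu\circ\det$, since this gives a vector supported on $BU_v$.

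In the mixed model, $\omega_{H,v}$ consists of Schwartz functions on $Y^*$ with values in the Weil representation $\omega_0$ of $\mathrm U(V_0)$. Take
$$\varphi(y)=\prod_i\kappa_i(y_i)1_{\mathrm{val}(y_i)=a_i}\cdot\varphi_0,$$
with $\varphi_0$ an eigenvector of $\mathrm U(V_0)$. The characters $\kappa_i$ give any prescribed action of the compact diagonal torus of $\mathrm{GL}(Y)$. If $V_0\neq0$, then $\omega_0$ is admissible of infinite dimension, so it allows $\nu$ of arbitrarily large conductor.

If the $a_i$ are far apart, in the appropriate order, then $\varphi$ is fixed by any given compact unipotent subgroup of $B\cap\mathrm{GL}(Y)$. The remaining unipotent elements act on $\varphi(y)$ through elements of $\mathrm{Heis}(V_0)$ that tend to $1$ as $y\to0$. So a compact set of them fixes $\varphi$ once all $a_i$ are large.

Only finitely many Bernstein components have $U_v$-fixed vectors. Hence some wild ramification subgroup acts trivially on the base changes of all their members, and on $\chi$ and $\mu$. Choose $\nu$ whose base change is non-trivial on this subgroup, and put $\vartheta_v=\nu\circ\det$. The subgroup then acts on $\bar\rho_\sigma^\vee\bar\chi\bar\mu^i$ by a non-trivial character of order prime to $p$, which kills the cohomology. ∎

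### 4.2. The place $\ell$

Fix $\mathfrak l\mid\ell$, so that $U_\ell=1+\ell^2M_n(\mathbb Z_\ell)$. Let $\beta_0$ be a companion matrix whose reduction has irreducible characteristic polynomial and non-zero trace. Put $\vartheta_\ell(1+X)=\mathbf e_\ell(\operatorname{tr}(\beta_0X)/\ell^3)$, where $\mathbf e_\ell$ is the standard additive character.

**Lemma 4.2.** *The character $\vartheta_\ell$ occurs in $\pi_\ell\otimes\omega_{H,\ell}$. There are an element $\gamma$ of wild inertia at $\mathfrak l$ and a primitive $\ell$-th root of unity $\zeta$ with the following property. If $\sigma$ contains $\vartheta_\ell$, then its base change is cuspidal, $\bar\rho_\sigma$ is absolutely irreducible, and $\bar\rho_\sigma(\gamma)=\zeta$.*

*Proof.* By (IRR) the base change of $\pi$ is cuspidal, so $\pi_\ell$ is generic. Up to an unramified twist, $\omega_{H,\ell}$ is the Schwartz space of $\mathbb Q_\ell^n$. So $\pi_\ell\otimes\omega_{H,\ell}$ contains the compact induction of $\pi_\ell$ from the mirabolic subgroup. By the Kirillov model it contains the Gelfand–Graev representation. Since $\beta_0$ is a companion matrix, $\vartheta_\ell$ agrees with a generic character on the upper unipotent part of $U_\ell$. Hence it occurs.

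An irreducible representation containing $\vartheta_\ell$ is supercuspidal. By [BH], its parameter is induced from a character of the unramified field $\mathbb Q_\ell(\beta_0)$ which sends $1+y$ to $\mathbf e_\ell(\operatorname{tr}(\beta_0y)/\ell^3)$ when $\ell^2\mid y$. The $n$ conjugates of this character are distinct on wild inertia, hence remain distinct modulo $p$. Take $\gamma$ corresponding to $1+\ell^2$. ∎

### 4.3. The place $\ell'$

An orthogonal basis of $V$, unimodular at $p$, gives a subgroup $\mathrm{SL}_2^n\subset G_n$. For $a\in\mathbb N^n$, let $t_a\in\mathrm{SL}_2(\mathbb Q_{\ell'})^n$ be diagonal with entries $\ell'^{\pm a_i}$. The signs are chosen so that $R(t_a)$ shrinks supports in the big cell towards $\Delta_n$.

**Lemma 4.3.** *Let $F=\sum a(\beta)q^\beta$ be an integral form on $G_n$. Suppose $a(\beta_1)$ is a unit and $a(\beta)=0$ for all other $\beta$ with the same diagonal as $\beta_1$. Then $F(z_0,t_a)$ is a unit for some $a$ with all $a_i$ arbitrarily large.*

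*Proof.* The restriction of $F$ to the product of $n$ connected modular curves is non-zero modulo $\mathfrak m$. On the $i$-th curve, our points are ordinary CM points whose conductor tends to infinity with $a_i$. So they have infinitely many distinct reductions. A product of infinite sets is dense in a product of irreducible curves. ∎

**Lemma 4.4.** *After enlarging $S$ by split primes and increasing $m'$, there is a finite sum $h=\sum_i\theta_{\varphi_i}f_i\in\mathcal A(m)$, with $\varphi_i\in\mathcal S_S$ and $f_i\in\pi\cap\mathcal A_S$, such that $h(1)$ is a unit.*

*Proof.* By Lemmas 4.1 and 4.2, there is a primitive $\vartheta$-eigenvector $\sum\varphi_i\otimes f_i$, where the $\varphi_i$ are Schwartz functions at $S^{\rm t}$. We may assume that $\varphi_1$ is primitive and that the $f_i$ are independent modulo $\mathfrak m$.

Choose a rational $y$, integral outside $S^{\rm t}\cup\{\ell'\}$, with $\varphi_1(y)$ a unit. Let $\varphi'$ be the characteristic function of a small $\ell'$-adic ball around $y$, and use $1_\Lambda$ at the other places. Lemma 4.3 applies to $\theta(\varphi_1\otimes\varphi')$. After translating $\varphi'$, the value $\theta_{\varphi_1\otimes\varphi'}(1)$ is a unit.

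So $\sum\theta_{\varphi_i\otimes\varphi'}(1)f_i$ is primitive. By strong approximation and Chebotarev's theorem, it takes a unit value at some $g$ supported on split primes other than $\ell$ and $p$. Put $h=\sum\theta_{\varphi_i\otimes\varphi'}R(g)f_i$. ∎

Let $\delta_m\in\mathcal A(m)$ be supported on $H(\mathbb Q)U(m)$ with $\delta_m(1)=1$.

**Proposition 4.5.** *After multiplying $m$ by a power of $\ell'$, the function $\mathbf L_{\chi\mu^i}\delta_m$ is primitive for all $i$ in some residue class.*

*Proof.* Choose $\chi_0=\chi\mu^{i_0}$ of large weight $k_0\equiv n+1\pmod{p-1}$, with $\mathcal L_{\chi_0}\equiv\mathbf L_{\chi_0}$ modulo $\mathfrak m$. For $v\in S\setminus\{\ell'\}$ put $b_v=\vartheta^{-1}1_{U(m)_v}$. The section $s_{b_v}$ is primitive and supported in the big cell. So $\hat s_{b_v}$ is a unit near some non-singular $\beta_v$.

By Dirichlet's theorem, there is $d>0$ close to every $\det\beta_v$ and of the form (an $S$-unit)$\cdot q$. Here $q$ is a prime whose class modulo $p$ we may prescribe. Hermitian forms over $E_v$ are classified by their determinant. So strong approximation for $\mathrm{SL}_n(E)$ gives a matrix $\beta_1=g^*\mathrm{diag}(1,\dots,1,d)g$ which is integral outside $S$ and close to every $\beta_v$.

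For $\beta_1$, the product of Siegel series in (3.1) is $1\pm\chi_0^+(q)^{-1}q^{n-k_0}$. As $p\ge5$, we may choose $q$ modulo $p$ so that this is a unit.

Let $\hat s_{\ell'}$ be the characteristic function of a small ball around $\beta_1$. Then Lemma 4.3 applies. For large $a$, the section $R(t_a)s_{\ell'}$ is supported in the open orbit. We obtain $b=\bigotimes b_v$ such that $\mathcal E_n(s_b)(1,1)$ is a unit.

Apply (3.2) to the characteristic function $f$ of $H(\mathbb Q)U'$, with $U'$ small. Then $\mathcal L_{\chi_0}R(b)f$ is primitive. If $U'_{\ell'}=U(m)_{\ell'}$, then $R(b)f$ is an integral combination of translates of $\delta_m$. So $\mathcal L_{\chi_0}\delta_m$ is primitive, and Lemma 3.1(2) concludes. ∎

### 4.4. Auxiliary places

From now on $S$, $m$ and $h$ are fixed. Let $E_0$ be the finite extension of $E$ cut out by $\bar\epsilon,\bar\chi,\bar\mu,\bar\rho_\pi$, the $\bar\rho_\sigma$ for $\sigma$ meeting $\mathcal A(m)$, and their conjugates. The element $\gamma$ acts trivially on the first four, and it is central in $\mathrm{Gal}(E_0/E)$.

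A split prime $q=\mathfrak q\bar{\mathfrak q}\notin S\cup\{p\}$ is *admissible* if $\mathrm{Frob}_{\mathfrak q}=\gamma$ in $\mathrm{Gal}(E_0/E)$. In particular $q\equiv1\pmod p$. A ring class character $\psi$ factors through $z\mapsto z/\bar z$. Composing with $\det$, we view it as a function on $H(\mathbb A_f)$, and then $\rho_{\sigma\otimes\psi}=\rho_\sigma\otimes\psi$.

**Lemma 4.6.** *Let $Q$ be a finite set of admissible primes, and $\psi$ a ring class character of $p$-power order unramified outside $Q$. The $\mathcal O$-span of the $\theta_\varphi f$, for $\varphi\in\mathcal S_{S\cup Q}$ and $f\in\pi\cap\mathcal A_{S\cup Q}$, contains $\psi\cdot t_Qh_\psi$. Here $t_Q$ is an invertible Hecke operator on $\mathcal A(m)$, and $h_\psi\in\mathcal A(m)$ is congruent to $h$ modulo $\mathfrak m$.*

*Proof.* Fix $q\in Q$. Consider $\mathrm{GL}_n(\mathbb Q_q)$-invariant functions of triples $(L_0,y,L)$, where $L_0,L$ are lattices in $\mathbb Q_q^n$ and $y$ is a vector. Let $\Phi_0$ be the characteristic function of the condition $y\in L_0=L$. Let $T_i$ sum over the sublattices of $L_0$ with quotient $\mathbb F_q^i$, and $T_i'$ over the superlattices of $L$ with quotient $\mathbb F_q^i$. Let $t$ be the resultant of
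$$P=\sum(-1)^iT_iX^{n-i}\qquad\text{and}\qquad P'=\sum(-1)^iT'_iX^{n-i}.$$

We claim that $t\Phi_0$ vanishes modulo $p$ at every triple fixed by an element $u\ne1$ of $p$-power order. As $p>n$ and $q\equiv1\pmod p$, the element $u$ is diagonalizable over $\mathbb Q_q$. Modulo $p$, only $u$-stable lattices contribute to the sums. On $u$-fixed triples, $P$ and $P'$ therefore factor according to the eigenspaces of $u$.

Choose an eigenspace with eigenvalue different from $1$. The vector $y$ has no component in it, so the corresponding factors $P_1$ and $P_1'$ act in the same way on $\Phi_0$. The resultant $t$ lies in the ideal generated by the coefficients of $P_1-P_1'$. This proves the claim.

Fix $L_0=\mathbb Z_q^n$. Let $C_q$ be the maximal $p$-quotient of $\mathbb F_q^\times$, and $U^1_q$ the kernel of $\det:\mathrm{GL}_n(\mathbb Z_q)\to C_q$. By the claim, $C_q$ acts freely on the $U_q^1$-orbits in the support of $t\Phi_0$ modulo $p$. This support is compact and open. Hence
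$$t\Phi_0\equiv\sum_{x\in C_q}x\Phi_1\pmod p$$
for a $U_q^1$-invariant, locally constant, compactly supported function $\Phi_1$ of $(y,L)$.

We map a function of $y$ to a Schwartz function at $q$, and a lattice $L$ to a translate of the $f_i$ in Lemma 4.4. This map sends $\Phi_0$ to $h$, and it is equivariant up to an unramified character congruent to $\pm1$. On $\mathcal A(m)$ the roots of $P$ are congruent to $\pm\zeta^{\pm1}$. On $\pi$ the roots of $P'$ are congruent to $\pm1$. So $t\Phi_0$ maps to $h$ times an invertible Hecke operator.

Do this at all $q\in Q$ at once, and let $h_1$ be the image of $\bigotimes\Phi_1$. The function $\sum_{x\in\prod C_q}\psi(x)^{-1}R(x)h_1$ lies in $\psi\mathcal A(m)$ and is congruent to $t_Qh$. ∎

## 5. Anticyclotomic twists of Selmer groups

### 5.1. Selmer modules

For a $\Gamma_{E,\Sigma}$-module $M$, let $Z(M)$ be the group of $1$-cocycles that vanish on $D_{\mathfrak p}$. It maps onto the classes trivial at $\mathfrak p$, with kernel $M^{D_{\mathfrak p}}/M^{\Gamma_E}$.

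Suppose $M$ is finite free over a complete noetherian local ring $B$ with finite residue field. The left exact functor $Y\mapsto Z(M\otimes_BY)$ is represented by a finite $B$-module $X(M)$, whose formation commutes with base change. Under (DIST), $X(\rho_\pi^\vee\chi)$ is the dual of the Selmer group. We define $X_{\mathbb Q}$ in the same way over $\mathbb Q$.

Let $\Sigma=S\cup\{p\}$, $k\ge n+2$ and $\chi^+(p)\not\equiv1$. The Bloch–Kato formula for Dirichlet characters, a consequence of the main conjecture ([MW], [HK]), says in $S$-imprimitive form that
$$\operatorname{ord}\operatorname{Fitt}X_{\mathbb Q}(\eta_\chi)=\operatorname{ord}\lambda_\chi.\tag{5.1}$$

### 5.2. Choice of twists

Let $\mathscr M$ be the finite set of representations $M=\bar\rho_\sigma^\vee\bar\chi\bar\mu^i$, for $\sigma$ meeting $\mathcal A(m)$ and $i\in\mathbb Z$. We realize them over a finite field $\mathbb F$. They have no cohomology at the non-split primes of $S$ or at admissible primes.

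The four absolutely irreducible representations
$$M,\qquad M^\vee(1),\qquad M^c,\qquad M^{c\vee}(1)\tag{5.2}$$
are pairwise non-isomorphic. Indeed, $\gamma$ acts on them by $\zeta^{-1},\zeta,\zeta,\zeta^{-1}$. Moreover $M^{c\vee}(1)\simeq M\otimes\bar\epsilon\,\bar\eta_{\chi\mu^i}^{-1}$, whose determinant differs from that of $M$ because $\chi^+(p)^n\not\equiv1$.

**Proposition 5.1.** *There is a constant $C$ with the following property. For infinitely many $N$, there are a set $Q_N$ of at most $C$ admissible primes and a ring class homomorphism $\psi_N:\Gamma_E\to\mathbb Z/p^N$, unramified outside $Q_N$, such that:*

1. *$\psi_N(\mathrm{Frob}_w)\not\equiv0\pmod{p^C}$ for every split place $w$ above $S\cup\{p\}$;*
2. *for all $M\in\mathscr M$ and $\Sigma=S\cup Q_N\cup\{p\}$, we have $t^C\in\operatorname{Fitt}X(M\otimes(1+t)^{\psi_N})$ in $\mathbb F[t]/t^{p^N}$.*

*Proof.* **Step 1: sequences satisfying (1).** Let $h_E$ be the class number, and write $w^{h_E}=(a_w)$. The elements $a_w/\bar a_w$ are not roots of unity. So some $u\in\Gamma_{E_0(\mu_{p^\infty})}$ has non-zero Kummer symbol in $\mathbb Z_p(1)$ on each of them. Choose $\mathfrak q$ with Frobenius $\gamma u$ on the field generated over $E_0(\mu_{p^N})$ by their $p^N$-th roots. For $\mathfrak a^{h_E}=(a)$, let $\psi_N(\mathfrak a)$ be the $p^N$-th power residue symbol of $a/\bar a$ at $\mathfrak q$. This satisfies (1).

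Consider any sequence satisfying (1) with $|Q_N|$ bounded. The number of generators of $X(M\otimes(1+t)^{\psi_N})$ is independent of $N$. Along a subsequence, each elementary divisor is constant or has length tending to infinity. Let $r(M)$ be the number of the latter. Choose the sequence so that $\sum_Mr(M)$ is minimal. We suppose $r=r(M)>0$ for some $M$, and derive a contradiction.

Write $M_L$ for the twisted module modulo $t^L$. Let $L$ be a large power of $p$, and let $N$ be large compared with $L$. All terms $O(1)$ below are independent of $L$ and $N$.

**Step 2: two classes of large order.** There is $C_0$ such that $t^{C_0}Z(M_L)$ is $t^{C_0}$ times a free module of rank $r$. By (1), all local invariants of $M_L$ and $M_L^\vee(1)$ have bounded length. So some $x\in t^{C_0}Z(M_L)$ has a cohomology class of order $t^{L-O(1)}$.

Let $Y_L\subset H^1(\Gamma_{E,\Sigma},M_L^\vee(1))$ be the classes trivial at all places above $\Sigma$ except $\mathfrak p$. The Greenberg–Wiles formula gives $\dim Y_{L'}=rL'+O(1)$ for $L'\le L$. Also $\dim Y_L[t^{L'}]\le\dim Y_{L'}+O(1)$. So some cocycle $y$ has a class in $Y_L$ of order $t^{L-O(1)}$.

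The cup product $x\cup y$ is everywhere locally trivial. Since $\mathcal O_E[1/S]$ is principal, $x\cup y=dz$ for a cochain $z$ on $\Gamma_{E,\Sigma}$ with values in $(\mathbb F[t]/t^L)(1)$.

**Step 3: a commutator.** Let $E_1$ be the compositum of $E_0(\mu_{p^N})$ and the field cut out by $\psi_N$. The element $\gamma$ is central in $\mathrm{Gal}(E_1/E)$ and acts on $M_L$ and $M_L^\vee(1)$ by scalars different from $1$. So restriction to $E_1$ is injective on $H^1$.

Consider the homomorphism $a\mapsto(x(a),y(a),x(cac),y(cac))$ on $\Gamma_{E_1}$. By (5.2), the $\mathbb F[t]$-span of its image is a direct sum of four submodules. The first two are $t^{O(1)}M_L$ and $t^{O(1)}M_L^\vee(1)$. For $a,b\in\Gamma_{E_1}$ we have
$$\pm z([a,b])=\langle x(a),y(b)\rangle-\langle x(b),y(a)\rangle.$$
For either sign $\kappa$, the expression $z([a,b])+\kappa z(c[a,b]c)$ is thus the restriction of a bilinear form on the span. This form is non-zero when $L$ is large. So some commutator $u=[a,b]$ satisfies $z(u)+\kappa z(cuc)\ne0$.

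For $g$ fixing $\mu_p$ with $g-1$ invertible on $M_L$, put
$$\Phi(g)=\langle(g-1)^{-1}x(g),y(g)\rangle-z(g).$$
Then $\Phi(gu)=\Phi(g)-z(u)$, and similarly for $cuc$. Hence, for either sign $\kappa$, some $g\in\{\gamma,\gamma u\}$ satisfies
$$\Phi(g)+\kappa\Phi(cgc)\neq0.\tag{5.3}$$

**Step 4: a new prime.** Both $\gamma$ and $u$ fix $\mu_{p^N}$ and the $p^N$-th roots of all $\Sigma$-units. Choose a split prime $\mathfrak q\mid q$ with Frobenius sufficiently close to $g$. Then $q$ is admissible. The power residue symbol of $a/\bar a$ at $\mathfrak q$ defines a ring class homomorphism $\alpha:\Gamma_E\to\mathbb Z/p^N$. It is totally ramified at $q$, unramified elsewhere, and trivial on the decomposition groups above $\Sigma$.

Put $\psi_N'=\psi_N+L\alpha$. It satisfies (1), and the twisted modules are unchanged modulo $t^L$. So the bounded elementary divisors persist, for every member of $\mathscr M$. By minimality, $r(M)$ is unchanged. Therefore $x$ lifts modulo $t^{2L}$ for both $\psi_N$ and $\psi_N'$.

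Now $(1+t)^{L\alpha}\equiv1+\alpha t^L$ modulo $t^{2L}$. So the difference of the two lifts is $t^Lx_1$, where $dx_1=-\alpha\cup x$ and $x_1$ vanishes on $D_{\mathfrak p}$. Thus $x_1\cup y-\alpha\cup z$ is a $2$-cocycle.

Its invariants above $\Sigma$ vanish, because there $\alpha=0$ and either $x_1$ or $y$ is a coboundary. At $\mathfrak q$ write $x=dm$, with $m=(g-1)^{-1}x(g)$. The cocycle $x_1-\alpha\cup m$ is a coboundary, so our class is $\alpha\cup(m\cup y-z)$. The second factor is unramified, with value $\Phi(g)$ on Frobenius.

The same calculation applies at $\bar{\mathfrak q}$ with $cgc$. Since $\alpha^c=-\alpha$, the sum of the invariants is a unit times $\Phi(g)+\kappa\Phi(cgc)$, for a sign $\kappa$ independent of all choices. By reciprocity this sum is $0$, contradicting (5.3). ∎

## 6. Selmer groups, congruences and $L$-values

In Sections 6.1 and 6.2, the set $S$ may be replaced by $S\cup Q$, and $\chi$ by any $\chi\mu^i$. Let $\rho$ be a residually absolutely irreducible $n$-dimensional representation of $\Gamma_{E,S\cup\{p\}}$ over a finite local $\mathcal O_0$-algebra. For $a\in\mathcal O_0[D_{\mathfrak p}]$ put
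$$d=(\chi(a)-\chi'(a))\det(\chi(a)-\rho(a)),\qquad n_0=\dim H^1\big(\Gamma_{E,S\cup\{p\}},\mathrm{Hom}(\bar\rho\oplus\bar\chi',\bar\chi)\big),$$
$$\mathfrak F(\rho,\chi)=d^{\,n_0+1}\operatorname{Fitt}X(\rho^\vee\chi).$$

### 6.1. Hecke algebras and Galois representations

Let $k>2(n+2)^2$. Let $A$ be a local factor of the cuspidal Hecke algebra of $G$ in weight $k$, and $r$ the product of the representations (M4) over its eigenforms.

The polynomial in (M3) has at most one unit root at each eigenform. Suppose it has a simple unit root $u\in A$. By weak admissibility, $r|_{D_{\mathfrak p}}$ has a rank one quotient $\chi_A=\epsilon^{-k}\mathrm{ur}(u^{-1})$, with values in $A^\times$.

**Lemma 6.1.** *Let $I\subset A$ be a proper ideal, and let $\rho$ be as above over $A/I$. Suppose that modulo $I$ we have $\operatorname{tr}r=\operatorname{tr}\rho+\chi+\chi'$ and $\chi_A=\chi|_{D_{\mathfrak p}}$. Then $\mathfrak F(\rho,\chi)\cdot\operatorname{Fitt}X_{\mathbb Q}(\eta_\chi)=0$ in $A/I$.*

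*Proof.* Put $(\rho_0,\rho_1,\rho_2)=(\rho,\chi,\chi')$. These are residually distinct. By [BC1, §§1.4, 1.5, 1.8], the algebra $A[r(\Gamma_E)]$ is a generalized matrix algebra, with idempotents $e_i$ and fractional ideals $A_{ij}\subset A[1/p]$. We have $A_{ij}A_{ji}\subset I$ for $i\neq j$, and the diagonal blocks reduce to the $\rho_i$. We may assume that the anti-involution $\iota(g)=\epsilon^{-n-1}(g)\,cg^{-1}c$ exchanges $e_1$ and $e_2$.

*The local condition.* Put $P(X)=\det(X-r(a))/(X-\chi_A(a))$ and $w=e_1P(r(a))=(w_0,w_1,w_2)$. By Cayley–Hamilton,
$$w\,r(g)=\chi_A(g)w\quad(g\in D_{\mathfrak p}),\qquad w_1\equiv d\pmod I.\tag{6.1}$$
Replace $A$ by its image in the components where $w_1\ne0$. The kernel is killed by $w_1$, so it now suffices to prove the lemma with $d^{n_0}$ in place of $d^{n_0+1}$.

Fix a component, and let $r_0$ be the irreducible constituent containing $\bar\chi$. By (6.1) it has the weight $k$ at $\mathfrak p$. By (M4), the sum of all its weights at $\mathfrak p$ and $\bar{\mathfrak p}$ is at most $2(n+2)^2$. So it has the weight $n+1-k$ at $\bar{\mathfrak p}$. As $k$ occurs only once in $r$, we get $r_0^c\simeq r_0^\vee\epsilon^{-n-1}$.

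Hence $r_0$ contains $\bar\chi'$, and $A_{12}$ is non-zero on every component. Since $k\pm1$ are not weights of $r$, (M4) shows that the pairing on $r_0$ is symmetric. An element of $A_{12}$ acts on $r_0$ as a multiple of $y\mapsto\langle x,y\rangle x$, where $x$ spans the image of $e_1$. So $\iota$ is the identity on $A_{12}$.

*The cocycles.* For $\{i,j\}=\{0,2\}$, put $Y_j=A_{1j}/(IA_{1j}+A_{1i}A_{ij})$. Then $\kappa_j(g)=e_1r(g)e_j\,\rho_j(g)^{-1}$ is a cocycle with values in $\rho_j^\vee\chi\otimes Y_j$. It is not a coboundary in any non-zero quotient of $Y_j$, because a coboundary, extended linearly, vanishes on $e_1A[r(\Gamma_E)]e_j$. In particular $Y_0\oplus Y_2$ has at most $n_0$ generators.

As $\iota$ fixes $A_{12}$, we have $\kappa_2(cgc)=-\kappa_2(g)$. So $\kappa_2$ extends to a cocycle of $\Gamma_{\mathbb Q}$ with values in $\eta_\chi\otimes Y_2$.

By (6.1), the cocycle $d\cdot\kappa_j$ vanishes on $D_{\mathfrak p}$ after subtracting a coboundary. This gives maps $X(\rho^\vee\chi)\to Y_0$ and $X_{\mathbb Q}(\eta_\chi)\otimes A/I\to Y_2$ whose cokernels are killed by $d$. Hence
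$$d^{\,n_0}\operatorname{Fitt}X(\rho^\vee\chi)\operatorname{Fitt}X_{\mathbb Q}(\eta_\chi)\subset\operatorname{Fitt}Y_0\cdot\operatorname{Fitt}Y_2.$$

*The determinant.* Let $\mathbf y_j$ be a column of generators of $A_{1j}$, and $B_j$ a square matrix of relations among their images in $Y_j$. After changing $B_j$ modulo $I$, we have
$$\begin{pmatrix}B_0&C\\C'&B_2\end{pmatrix}\begin{pmatrix}\mathbf y_0\\\mathbf y_2\end{pmatrix}=0,$$
where $C$ has entries in $A_{20}$ and $C'$ has entries in $A_{02}$. The vector is non-zero on every component, so the determinant vanishes. Each term of the determinant has as many entries from $C$ as from $C'$, and $A_{20}A_{02}\subset I$. So $\det B_0\det B_2\in I$, which proves $\operatorname{Fitt}Y_0\cdot\operatorname{Fitt}Y_2=0$. ∎

### 6.2. Lowering the weight

Let $\mathcal N\subset\mathcal A_S$ be a finitely generated Hecke-stable module. Suppose its Hecke algebra $\mathbb T$ over $\mathcal O_0$ is local, with absolutely irreducible residual representation. Then there is a Galois representation $\rho_{\mathbb T}$ over $\mathbb T$.

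**Proposition 6.2.** *Let $f\in\mathcal N$, $0\neq x\in\mathcal O$ and $D\in\mathfrak F(\rho_{\mathbb T},\chi)$. If $\mathbf L_\chi f\equiv0\pmod x$, then*
$$\mathbf L_{\chi\mu^{-1}}(\theta_\varphi\cdot Df)\equiv0\pmod x\qquad\text{for all }\varphi\in\mathcal S_S.$$

*Proof.* Fix $\varphi$ and a point of $H(\mathbb Q_S)$. Let $b$ be the characteristic function of a small neighbourhood of this point, and let $s$ be given by Proposition 3.3(3).

Replace $\chi$ by $\chi\mu^{j!}$ with $j$ large. Modulo $x$, this changes neither $\mathfrak F$ nor the operators $\mathbf L$, and the level of $s$ stays bounded. So we may assume that $k$ is as large as we like, and use $\mathcal L$ in place of $\mathbf L$. By Proposition 3.3(2) and (M2), $\mathcal K(f,s)$ is congruent modulo $\lambda_\chi x$ to a cusp form.

Let $\mathbb H$ be the abstract Hecke algebra of $G$. By Proposition 3.3(1), there is a surjection $\mathbb H\to\mathbb T$ compatible with $f\mapsto\mathcal K(f,s)$. The operators (M3) do map to $\mathbb T$ for large $k$: the contribution of $\rho_{\mathbb T}$ consists of fixed elements of $\mathbb T[1/p]$ multiplied by positive powers of $p^k$. The unit root maps to $p^k/\chi(\mathfrak p)$.

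Let $\mathfrak J\subset\mathbb H$ be the annihilator of the cusp forms. Then $\mathbb T/\mathfrak J\mathbb T$ is either zero or a ring $A/I$ as in Lemma 6.1. Let $\lambda_0$ generate $\operatorname{Fitt}X_{\mathbb Q}(\eta_\chi)$. In both cases, some element of $\mathfrak J$ maps to $\lambda_0D$. Applying it to the congruence gives
$$\lambda_0\mathcal K(Df,s)\equiv0\pmod{\lambda_\chi x}.$$
By (5.1), $\mathcal K(Df,s)\equiv0\pmod x$. Now take the coefficient of $q$. ∎

### 6.3. Non-vanishing modulo $p$

Take $Q_N$ and $\psi_N$ from Proposition 5.1. Let $\zeta_N$ be a primitive $p^N$-th root of unity, and put $\Psi_N=\zeta_N^{-\psi_N}$. Let $h_N=h_{\Psi_N}$ be given by Lemma 4.6. We write $\mathbf L^N$ for the operator $\mathbf L$ formed with $S\cup Q_N$.

**Theorem 6.3.** *For every $i\in\mathbb Z$, we have $\operatorname{ord}\mathbf L^N_{\chi\mu^i}(\Psi_Nh_N)\to0$ as $N\to\infty$.*

*Proof.* We first show that for each $i$ there are $\varepsilon_N\to0$ such that
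$$\operatorname{ord}\mathbf L^N_{\chi\mu^{i-1}}(\Psi_N\theta_\varphi f)\ \ge\ \operatorname{ord}\mathbf L^N_{\chi\mu^i}(\Psi_Nf)-\varepsilon_N\tag{6.2}$$
for all $f\in\mathcal A(m)$ and $\varphi\in\mathcal S(m)$.

We may assume that $f$ lies in the localization of $\mathcal A(m)$ at a maximal ideal $\mathfrak n$ of its Hecke algebra. Apply Proposition 6.2 to $\mathcal N=\Psi_N\mathcal A(m)_{\mathfrak n}$. Its Hecke algebra is a quotient of $\mathbb T_{\mathfrak n}\otimes_{\mathbb Z_p}\mathbb Z_p[\zeta_N]$, where $\mathbb T_{\mathfrak n}$ is independent of $N$. Modulo $\mathfrak n$, this ring is a quotient of $\mathbb F[t]/t^{p^N}$, with $t=\zeta_N-1$.

Let $a$ be a Frobenius element at $\mathfrak p$ that fixes $\mu_{p^\infty}$. The first factor of $d$ is a unit, since $\chi^+(p)\not\equiv1$. The second has bounded $t$-adic order, by Proposition 5.1(1). The integer $n_0$ is bounded because $|Q_N|$ is.

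By Proposition 5.1(2), the ideal $\mathfrak F$ therefore contains an element $D_N\equiv(\zeta_N-1)^{C'}\pmod{\mathfrak n}$, with $C'$ fixed. The valuations of the eigenvalues of $D_N$ tend to $0$, and the rank of $\mathcal N$ is fixed. So the scalar $\det(D_N|\mathcal N)$, which is a multiple of $D_N$, has valuation tending to $0$. This proves (6.2).

Now suppose the theorem fails, so the valuation stays above a positive constant along a subsequence. Fix $J$ large enough for Lemma 3.2, and such that $i-J$ lies in the residue class of Proposition 4.5. Apply (6.2) $J$ times. For large $N$ we get
$$\mathbf L^N_{\chi\mu^{i-J}}(\Psi_N\theta_{\varphi_1}\cdots\theta_{\varphi_J}h_N)\equiv0\pmod{\mathfrak m}$$
for all $\varphi_1,\dots,\varphi_J\in\mathcal S(m)$.

By Lemma 3.2, we may replace the product of theta series by the characteristic function of $H(\mathbb Q)U(m)$. Since $h_N(1)$ is a unit and $\Psi_N\equiv1$, this gives $\mathbf L^N_{\chi\mu^{i-J}}\delta_m\equiv0\pmod{\mathfrak m}$.

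On $\mathcal A(m)$, the operators $\mathbf L^N$ and $\mathbf L$ differ by the Euler factors at $Q_N$. These are invertible, because their eigenvalues are congruent to $(1-\zeta^{\pm1})^n$. This contradicts Proposition 4.5. ∎

### 6.4. Conclusion

**Theorem 6.4.** *Let $p>n+2$ and $k\ge n+1$, and assume (IRR), (PS) and (DIST). Then*
$$\operatorname{ord}L^{\rm alg}_S(\pi,\chi)\le\operatorname{len}\mathrm{Sel}_S(\pi,\chi).$$

*Proof.* We may assume that the Selmer group is finite. Work with $S\cup Q_N$. By (DIST), some $a\in\mathcal O_0[D_{\mathfrak p}]$ acts by $1$ on $\bar\chi$ and nilpotently on $\bar\rho_\pi\oplus\bar\chi'$. For this $a$ the element $d$ is a unit. So $\mathfrak F(\rho_\pi,\chi)$ has a generator $D$ of valuation $\operatorname{len}\mathrm{Sel}_{S\cup Q_N}(\pi,\chi)$.

Put $x=L^{\rm alg}_{S\cup Q_N}(\pi,\chi)$. It is non-zero by Jacquet–Shalika. By Lemma 3.1(3), $\mathbf L^N_\chi f\equiv0\pmod x$ for all $f\in\pi\cap\mathcal A_{S\cup Q_N}$. Proposition 6.2 gives
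$$D\cdot\mathbf L^N_{\chi\mu^{-1}}(\theta_\varphi f)\equiv0\pmod x$$
for all such $f$ and all $\varphi\in\mathcal S_{S\cup Q_N}$.

By Lemma 4.6, we may replace $\theta_\varphi f$ by $\Psi_Nt_{Q_N}h_N$. The invertible operator $t_{Q_N}$ commutes with $\Psi_N^{-1}\mathbf L^N\Psi_N$ on $\mathcal A(m)$, so we may drop it. Using (2.1), we obtain
$$\operatorname{ord}L^{\rm alg}_S(\pi,\chi)-\operatorname{len}\mathrm{Sel}_S(\pi,\chi)\ \le\ \operatorname{ord}x-\operatorname{ord}D\ \le\ \operatorname{ord}\mathbf L^N_{\chi\mu^{-1}}(\Psi_Nh_N).$$
The left side does not depend on $N$, and the right side tends to $0$ by Theorem 6.3. ∎
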